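\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[nottoc]{tocbibind}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{{\mathbb{T}^2}}
\newcommand{\h}{h_{\mathrm{top}}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\swapnumbers
\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem*{thm1}{Theorem I}
\newtheorem*{thm2}{Theorem II}
\newtheorem*{thm3}{Theorem III}
\theoremstyle{definition}
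\newtheorem{rem}[defn]{Remark}

\begin{document}

\title{Non-integrable real-analytic Finsler geodesic flows\\
and twist maps with zero topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A real-analytic geodesic flow on a closed surface has zero topological entropy if it admits a non-constant analytic first integral. We show that the converse fails for reversible Finsler metrics. Arbitrarily close to the flat 2-torus and to the round 2-sphere we find real-analytic reversible Finsler metrics of zero entropy whose hyperbolic closed geodesics are dense in a set of almost full Liouville measure. Every $C^1$ first integral is critical on this set. The construction also gives non-integrable analytic twist maps of zero entropy, and analytic elliptic fixed points with twist at which the Birkhoff normalization diverges although there are no transverse homoclinic points nearby.
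\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction and main results}

A Finsler metric on a closed surface $\Sigma$ is a function $F:T\Sigma\to[0,\infty)$ which is positively homogeneous of degree one in the fibres, such that off the zero section $F^2$ is smooth with positive definite fibrewise Hessian. We call $F$ reversible if $F(-v)=F(v)$, and analytic if it is real-analytic off the zero section. The geodesic flow
\[ \phi^t:S\Sigma\to S\Sigma,\qquad S\Sigma=\{F=1\}, \]
preserves the Liouville measure, which we normalize to have mass one. We say that $\phi^t$ is \emph{integrable} if there is an invariant $C^1$ function $G:S\Sigma\to\R$ with $dG\neq0$ almost everywhere.

If $F$ and $G$ are analytic, then $\h(\phi^t)=0$ by a theorem of Paternain \cite{paternain}. For Riemannian geodesic flows in higher dimensions cf.\ the recent preprints \cite{chenjiang}, \cite{liu}. We are interested in the opposite implication: is an analytic geodesic flow with $\h(\phi^t)=0$ on a surface integrable? There is some evidence for this. By results of Angenent \cite{angenent} for twist maps and of Glasmachers and Knieper \cite{gk} for the Riemannian 2-torus, zero entropy forces invariant circles, respectively tori, of every rotation number. Our main result, proven in section \ref{sec final}, answers the question in the negative for reversible Finsler metrics.

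\begin{thm1}
Let $\Sigma$ be the flat torus $\T=\R^2/2\pi\Z^2$ or the round sphere $S^2$, and let $\gamma\in(0,1)$. Every $C^\infty$-neighborhood of the standard metric on $\Sigma$ contains an analytic reversible Finsler metric whose geodesic flow has the following properties:
\begin{itemize}
\item[(i)] $\h(\phi^t)=0$,
\item[(ii)] the closure $\Lambda\subset S\Sigma$ of the union of the hyperbolic closed orbits has Liouville measure $>1-\gamma$,
\item[(iii)] every $C^1$ first integral $G$ has $dG=0$ on $\Lambda$.
\end{itemize}
In particular $\phi^t$ is not integrable, and its analytic first integrals are constant.
\end{thm1}

The closest earlier results are the following. Katok \cite{katok} constructed smooth non-reversible Finsler metrics on $S^2$ with ergodic geodesic flow and zero entropy. Schr\"oder \cite{schroeder} obtained smooth reversible Finsler metrics of zero entropy, among them metrics on $\T$, that have open ergodic components. His examples start from a flow that is periodic on a proper open subset of the phase space, which is impossible for an analytic flow. In the analytic category, Berger \cite{berger1}, \cite{berger2} constructed transitive area-preserving pseudo-rotations; such maps have a single rotation number and are not twist maps. In higher dimensions, Butler found analytic geodesic flows of zero entropy that are not integrable \cite{butler1}, or only smoothly integrable \cite{butler2}.

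For area-preserving maps we obtain the next theorem. Its second part should be compared with the results of Siegel \cite{siegel} and Zehnder \cite{zehnder}: near analytic elliptic points, divergence of the normalization and transverse homoclinic points are both generic. The former does not force the latter, even with twist and a Diophantine rotation number.

\begin{thm2}
\begin{itemize}
\item[(i)] For $\gamma\in(0,1)$ there is an analytic area-preserving monotone twist diffeomorphism of $(\R/\Z)\times[0,1]$ with zero topological entropy, such that every invariant $C^1$ function is critical on a set of area $>1-\gamma$.
\item[(ii)] For every irrational $\omega\in(0,1)$ there is an analytic area-preserving map $f$, defined near $0\in\R^2$, for which $0$ is an elliptic fixed point with multipliers $e^{\pm2\pi i\omega}$ and non-zero first Birkhoff invariant, such that the following hold. The map $f$ has zero topological entropy on an invariant closed disk around $0$, and every germ at $0$ of an analytic first integral is constant. In particular, no analytic change of coordinates brings $f$ into Birkhoff normal form.
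\end{itemize}
\end{thm2}

Both theorems follow from a statement on contact forms, which we prove in section \ref{sec many}. It says that infinitely many resonant tori of an integrable flow can be opened into pendulum-like zones, without splitting any separatrix and without losing analyticity. The notation is fixed in section \ref{sec def}. Briefly, $M$ is the unit cotangent bundle of the standard metric on $\Sigma$ and $\iota$ is the flip $\xi\mapsto-\xi$. The contact form $\lam_0$ is integrable, with angles $x\in\T$ and first integral $z$, and $I$ is an interval of values of $z$ covering one half of $M$.

\begin{thm3}
Let $(M,\lam_0)$ be one of the models in definition \ref{def models}, and let $I_1,I_2,\ldots\subset I$ be pairwise disjoint non-empty open intervals. In every $C^\infty$-neighborhood of $\lam_0$ there is a contact form $\lam$ with $\iota^*\lam=-\lam$ and the following properties.
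\begin{itemize}
\item[(i)] $\lam$ and $\iota$ are analytic for some analytic structure on the smooth manifold $M$. This structure is the standard one outside the closure of $\{z\in\bigcup_n(I_n\cup\iota I_n)\}$.
\item[(ii)] For each $n$ the Reeb flow of $\lam$ has a pendulum zone $W_n\subset\{z\in I_n\}$. Its hyperbolic orbit is $\{z=\zeta_n,\ k_n\cdot x=\pi \bmod 2\pi\}$, where $\zeta_n\in I_n$ and $k_n\in\Z^2$ is primitive with $|k_n|\geq n$.
\item[(iii)] Every level set of $z$ outside $\bigcup_n(W_n\cup\iota W_n)$ is invariant.
\item[(iv)] If $\Sigma=S^2$, the $5$-jet of $\lam-\lam_0$ vanishes along $\{z=\pm1\}$.
\end{itemize}
\end{thm3}

We change the complex structure of a complexification of $M$ near each resonance and then apply the theorem of Newlander and Nirenberg. Obtaining analytic conservative maps from a deformed analytic structure is a method of Berger \cite{berger0}, \cite{berger2}. Similar gluings are classical in the realization of analytic moduli, cf.\ \cite{mr}. Complex holes around resonances, and the singular part that a pendulum contributes to the action variables, play a central role in Krikorian's paper \cite{krikorian}. Our task is to make these singular parts match exactly at infinitely many resonances at once.

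\begin{rem}
Theorem I has two limitations. First, our metrics are Finsler, and we do not settle the question for analytic Riemannian metrics on surfaces. Second, an open and dense set of small measure is still fibred by invariant tori, so there are non-constant smooth first integrals. These are all critical on $\Lambda$.
\end{rem}

\section{Definitions, tools and notation}\label{sec def}

Throughout, ``analytic'' means real-analytic. A holomorphic function $f$ on a conjugation-invariant domain is called \emph{real} if $f(\bar z)=\overline{f(z)}$. For $u,v\in\C^2$ we write $u\cdot v=u_1v_1+u_2v_2$.

The Reeb field $R$ of a contact form $\lam$ on a 3-manifold is defined by $\lam(R)=1$ and $i_Rd\lam=0$. The Legendre transform conjugates a Finsler geodesic flow to the Reeb flow of the canonical 1-form $\lam_{\mathrm{can}}$ on the unit cotangent bundle, and the Liouville measure becomes the normalized contact volume. We write $M\subset T^*\Sigma$ for the unit cotangent bundle of the standard metric, $\lam_\st=\lam_{\mathrm{can}}|_M$ and $\iota(\xi)=-\xi$.

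\subsection{Analytic structures}

We use two classical theorems.

\begin{thm}[Newlander, Nirenberg \cite{nn}]\label{NN}
A smooth almost complex structure with vanishing Nijenhuis tensor is induced by a holomorphic atlas.
\end{thm}

\begin{thm}[Morrey \cite{morrey}, Grauert \cite{grauert}]\label{MG}
Every closed analytic manifold embeds analytically into a euclidean space. Consequently, the analytic maps between two closed analytic manifolds are $C^\infty$-dense in the smooth maps.
\end{thm}

The second theorem allows us to forget which analytic structure on $M$ has been used.

\begin{prop}\label{finsler}
Let $\lam$ be a 1-form on $M$ with $\iota^*\lam=-\lam$, sufficiently $C^\infty$-close to $\lam_\st$. Suppose that $\lam$ and $\iota$ are analytic for some analytic structure $M'$ on the smooth manifold $M$. Then there are an analytic reversible Finsler metric $F$ on $\Sigma$ and an analytic diffeomorphism $H$ from $M'$ onto the unit cotangent bundle of $F$ with $H^*\lam_{\mathrm{can}}=\lam$. As $\lam\to\lam_\st$ in $C^\infty$, they can be chosen such that $H$ tends to the inclusion $M\subset T^*\Sigma$ and $F$ tends to the standard metric.
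\end{prop}

\begin{proof}
The involution $\iota$ acts freely. By theorem \ref{MG}, the identity $M'/\iota\to M/\iota$ is a $C^\infty$-limit of analytic diffeomorphisms. Lifting one of them gives an analytic diffeomorphism $h:M'\to M$ which commutes with $\iota$ and is as close to $\id$ as we wish. The forms
\[ \theta_t=(1-t)\lam_\st+t\,h_*\lam,\qquad t\in[0,1], \]
are analytic contact forms with $\iota^*\theta_t=-\theta_t$.

We now use Moser's proof of Gray stability. Let $v_t\in\ker\theta_t$ be the unique vector field such that $\dot\theta_t+i_{v_t}d\theta_t$ vanishes on $\ker\theta_t$. It is analytic and $\iota$-invariant. Its flow $g_t$ satisfies $g_1^*\theta_1=e^u\lam_\st$ for an analytic $\iota$-invariant function $u$. Both $g_1-\id$ and $u$ are $C^\infty$-small if $\theta_1-\lam_\st$ is.

The map $s(\xi)=e^{u(\xi)}\xi$ has $s^*\lam_{\mathrm{can}}=e^u\lam_\st$. Its image is an analytic hypersurface meeting each fibre of $T^*\Sigma$ in a symmetric convex curve of positive curvature. Hence it is the unit cotangent bundle of an analytic reversible Finsler metric $F$. Take $H=s\circ g_1^{-1}\circ h$.
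\end{proof}

\subsection{The integrable models}

\begin{defn}\label{def models}
\begin{itemize}
\item For $\Sigma=\T$ we have $M=\T\times\R/2\pi\Z$ with coordinates $(x,z)$, and $\iota(x,z)=(x,z+\pi)$. Set
\[ \lam_0=\lam_\st=\Gamma_0(z)\cdot dx,\quad \Gamma_0(z)=(\cos z,\sin z),\quad I=(0,\pi),\quad \chi=1,\quad Q=\id. \]
\item For $\Sigma=S^2$ identify $M$ with $SO(3)$, where a matrix $B$ represents the unit vector $Be_2$ at the point $Be_1$. Then $\iota(B)=B\diag(1,-1,-1)$. Let $z=B_{33}$. On $\{|z|<1\}$ we use the Euler angles $B=R_3(x_1)R_2(\vartheta)R_3(x_2)$, where $R_j$ is the rotation about $e_j$ and $z=\cos\vartheta$. Here
\[ \lam_\st=z\,dx_1+dx_2,\qquad \iota(x_1,x_2,z)=(x_1+\pi,-x_2,-z). \]
For a parameter $\tau\in(0,1)$ set
\begin{gather*}
\lam_0=\frac{\lam_\st}{1+\tau z^2}=\Gamma_0(z)\cdot dx,\qquad \Gamma_0(z)=\frac{(z,1)}{1+\tau z^2},\\
I=(0,1),\qquad \chi(z)=(1-z^2)^4,\qquad Q=\diag(1,-1).
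\end{gather*}
\end{itemize}
\end{defn}

We regard $K=z(M)$ as a subset of $\C/2\pi\Z$ and also write $\iota$ for the induced map $z\mapsto z+\pi$, respectively $z\mapsto-z$. In both cases
\[ I\cap\iota I=\emptyset,\qquad \chi\circ\iota=\chi,\qquad \iota^*(k\cdot dx)=(Qk)\cdot dx. \]
With respect to the contact volume of $\lam_\st$, the function $z$ is uniformly distributed in $K$.

A curve $\Gamma$ is \emph{non-degenerate} at a point if
\[ \det(\Gamma,\Gamma')\neq0\quad\text{and}\quad\det(\Gamma',\Gamma'')\neq0 \]
there. These are the contact condition and the twist condition for $\Gamma(z)\cdot dx$. The curve $\Gamma_0$ is non-degenerate on all of $K$. For the sphere, put $q=1+\tau z^2$. Then $\det(\Gamma_0,\Gamma_0')=-q^{-2}$, and $(q\Gamma_0)''=0$ gives $\det(\Gamma_0',\Gamma_0'')=(q''/q)\det(\Gamma_0,\Gamma_0')$.

\begin{defn}
A \emph{pendulum zone} of a flow on $M$ is an invariant set $\{z_-\leq z\leq z_+\}\cong\T\times[z_-,z_+]$ which is a union of two closed orbits, one of them hyperbolic, two cylinders of orbits homoclinic to the hyperbolic one, and invariant tori. The tori are required to be the components of the regular level sets of a smooth first integral on the zone.
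\end{defn}

\subsection{Complexification}

Let $M^\C$ be $(\C/2\pi\Z)^3$, respectively $SO(3,\C)$. Write $\JJ_0$ for its complex structure and $\sigma$ for complex conjugation, whose fixed point set is $M$. The maps $z$ and $\iota$ extend holomorphically, and $\iota$ commutes with $\sigma$. Let $V$ be the open $\frac12$-neighborhood of $K$ in $\C/2\pi\Z$. We fix a relatively compact open neighborhood $N\subset M^\C$ of $M$, invariant under $\sigma$ and $\iota$, on whose closure $z$ is within distance less than $\frac12$ of $K$. The form $\lam_0$ is holomorphic on $N$. All $C^r$-norms on $N$ refer to a fixed $\iota$-invariant Riemannian metric on $M^\C$.

\begin{rem}\label{rem complex}
The following two facts are obvious for the torus.
\begin{itemize}
\item[(i)] Over the strip $\Omega=\{\re z\in I\}$, the coordinates $(x,z)$ identify $M^\C$ biholomorphically with $(\C/2\pi\Z)^2\times\Omega$, and $\sigma$ becomes conjugation of the coordinates. For the sphere, $\sin\vartheta=\sqrt{1-z^2}$ is holomorphic and non-zero on $\Omega$. The equation $(B_{13},B_{23})=\sin\vartheta\,(\cos x_1,\sin x_1)$ determines $x_1$. The matrix $R_2(-\vartheta)R_3(-x_1)B$ then fixes $e_3$, which determines $x_2$.
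\item[(ii)] The forms $\chi(z)\,dx_j$ extend holomorphically to $N$. For the sphere this follows from
\[ (1-z^2)\,dx_1=B_{13}\,dB_{23}-B_{23}\,dB_{13},\qquad dx_2=\lam_\st-z\,dx_1. \]
On $M$ the function $1-z^2$ vanishes to second order along the two circles $\{z=\pm1\}$. Hence the $5$-jets of $\chi\,dx_j$ vanish along these circles.
\end{itemize}
\end{rem}

\section{Opening a single resonance}\label{sec one}

In this section we fix $z_0\in I$ and a real holomorphic curve $\Gamma_*$ with values in $\C^2$, defined near $z_0$ and non-degenerate at $z_0$. We assume that $z_0$ is \emph{resonant}, i.e.\ $\Gamma_*'(z_0)\in\R k$ for a primitive $k\in\Z^2$. Complete $k$ to a basis $k,\tilde k$ of $\Z^2$ and put $\vp=k\cdot x$, $\psi=\tilde k\cdot x$. For any curve $\Gamma$ we write
\[ \Gamma=Xk+Y\tilde k,\qquad\text{so that}\qquad\Gamma\cdot dx=X\,d\vp+Y\,d\psi. \]
The components of $\Gamma_*$ satisfy
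\[ Y_*'(z_0)=0,\qquad X_*'(z_0)\neq0,\qquad c:=\tfrac12Y_*''(z_0)\neq0. \]
For $\delta>0$ let $D(r)=\{|z-z_0|<r\delta\}$. We only consider $\delta<\frac1{20}$ so small that $\overline{D(10)}$ lies in $\Omega\cap V$ and in the domain of $\Gamma_*$. Let $\BB(\eta)$ be the set of holomorphic maps $\Gamma:D(10)\to\C^2$ with $\sup|\Gamma-\Gamma_*|<\eta$.

\subsection{The matching condition}

\begin{lemma}\label{coordinate}
For every sufficiently small $\delta$ there is $\eta>0$ such that the following hold for all $\Gamma\in\BB(2\eta)$.
\begin{itemize}
\item[(i)] On $D(9)$ the functions $|X'|$ and $|XY'-X'Y|$ have a positive lower bound independent of $\Gamma$.
\item[(ii)] There are $\zeta\in D(1)$ and a holomorphic function $w$ on $D(9)$ with
\[ w(\zeta)=0,\quad Y=Y(\zeta)+cw^2,\quad |w'-1|\leq\tfrac1{50},\quad |w-(z-z_0)|\leq\tfrac\delta4. \]
\item[(iii)] $w$ is injective, and its inverse $Z$ is defined on $\Delta=\{|w|<8\delta\}$.
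\end{itemize}
Moreover $\zeta,w,Z$ depend holomorphically on $\Gamma$, and they are real if $\Gamma$ is real.
\end{lemma}

\begin{proof}
Near $z_0$ we have $Y_*=Y_*(z_0)+cw_*^2$ with $w_*'(z_0)=1$. Choose $\delta$ such that on $\overline{D(10)}$ we have $|w_*'-1|\leq\frac1{100}$ and the functions in (i) have no zeros for $\Gamma_*$. For small $\eta$, claim (i) follows from Cauchy's estimates.

By Rouch\'e's theorem, $Y'$ has exactly one zero $\zeta$ in $D(9.5)$, and the only zero of $Y-Y(\zeta)$ there is the double zero $\zeta$. So $(Y-Y(\zeta))/c$ has a holomorphic square root $w$ close to $w_*$. This gives (ii) for small $\eta$. Since $\re w'>0$ on the convex set $D(9)$, the function $w$ is injective. Its image contains $\Delta$ by Rouch\'e's theorem. The last assertion follows from the implicit function theorem and uniqueness.
\end{proof}

We fix such $\delta$ and $\eta$, and use $Z$ to regard functions of $z$ as functions of $w$. From now on $\e>0$ is a sufficiently small parameter. The required smallness and the constants in $O(\e)$ may depend on everything fixed so far, but not on $\Gamma\in\BB(2\eta)$.

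\begin{defn}
The \emph{pendulum energy} is $P(\vp,y)=y^2-\e\cos\vp$. For $|w|>\delta/4$ the level set $\{P=w^2\}$ contains the graph of $y(\cdot,w)$, with mean value $A(w)$, where
\[ y(\vp,w)=w\sqrt{1+\e w^{-2}\cos\vp},\qquad A(w)=\frac1{2\pi}\int_0^{2\pi}y(\vp,w)\,d\vp. \]
\end{defn}

The function $A$ is odd, real and holomorphic, and $A(w)/w=1+O(\e)$. Its Laurent series contains negative powers of $w$. Therefore a pendulum can only be glued in after a suitable singular part has been added to $\Gamma$. The next lemma provides this part.

\begin{lemma}\label{matching}
For small $\e$ one can assign to each $\Gamma\in\BB(\eta)$ a holomorphic function $T=\TT(\Gamma)$ on $(\C/2\pi\Z)-\overline{D(1)}$ and holomorphic functions $a,b$ on the disk of radius $64\delta^2$, all real if $\Gamma$ is real, such that the following hold.
\begin{itemize}
\item[(i)] $\sup|T|=O(\e)$, and $\TT$ is Lipschitz with constant $O(\e)$ for the supremum norms.
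\item[(ii)] $a,b$ are bounded independently of $\Gamma$ and $\e$, and $a(w^2)+b(w^2)w=X+O(\e)$ on $\Delta$.
\item[(iii)] For $2\delta\leq|w|<8\delta$ we have
\begin{equation}\label{match}
X+\chi T=a(w^2)+b(w^2)A(w).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We carry out the construction for $\Gamma\in\BB(2\eta)$. For a bounded holomorphic function $U$ on $\Delta$ set
\begin{align*}
f_U(w)&=\Big(\frac{A(w)}w-1\Big)\,\frac{U(w)-U(-w)}2,\qquad \tfrac\delta4<|w|<8\delta,\\
T_U(z)&=\frac1{4\pi i}\oint_{|w|=\delta/2}\frac{f_U(w)}{\chi(Z(w))}\,\cot\Big(\frac{z-Z(w)}2\Big)\,Z'(w)\,dw.
\end{align*}
The map $Z$ sends the contour into $\overline{D(3/4)}$, and $\chi$ has no zeros on $\overline{D(10)}$. Hence $T_U$ is holomorphic on $(\C/2\pi\Z)-\overline{D(1)}$, and both $f_U$ and $T_U$ are bounded by $O(\e)\sup|U|$.

The function $\frac12\cot\frac u2-\frac1u$ is holomorphic for $|u|<2\pi$. Thus, up to a function holomorphic on $D(10)$, $T_U$ is the part of the Cauchy decomposition of $f_U/\chi$ that is holomorphic outside the contour. It follows that $f_U-\chi T_U$, defined for $2\delta\leq|w|<8\delta$, extends holomorphically to $\Delta$. Call the extension $\LL U$. By the maximum principle, the linear operator $\LL$ has norm $O(\e)$ on the Banach space of bounded holomorphic functions on $\Delta$. We define
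\[ U=(1+\LL)^{-1}X,\qquad T=T_U,\qquad U(w)=a(w^2)+b(w^2)w. \]
Then (ii) holds, the bound for $b$ coming from the Schwarz lemma. Moreover
\[ X+\chi T=U+\LL U+\chi T_U=U+f_U=a(w^2)+b(w^2)A(w). \]
All operations preserve real functions.

It remains to prove the Lipschitz estimate. Let $\Gamma$ vary in a complex line. By lemma \ref{coordinate}, $X\circ Z$ and $\LL$ vary holomorphically, hence so does $T(z)$ for each $z$. Since $T=O(\e)$ on $\BB(2\eta)$, Cauchy's estimate bounds the derivative of $\TT$ on the convex set $\BB(\eta)$ by $O(\e)$.
\end{proof}

\subsection{Gluing in the pendulum}

Let $\Gamma\in\BB(\eta)$ be real and $T=\TT(\Gamma)$. Through $z$, the function $w$ is defined on an open part of $N$. We write
\[ N_\Gamma=N\cap\{|w|<7\delta\},\qquad W=M\cap\{|w|\leq6\delta\}. \]

\begin{prop}\label{gluing}
For small $\e$ there are a smooth complex-valued 1-form $\mu$ and a smooth integrable complex structure $\JJ$ on $N$ with the following properties.
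\begin{itemize}
\item[(i)] Outside $\{|w|\leq5\delta\}$ we have $\JJ=\JJ_0$ and $\mu=\chi T\,k\cdot dx$.
\item[(ii)] The form $\Gamma\cdot dx+\mu$ is $\JJ$-holomorphic on $N_\Gamma$.
\item[(iii)] $\sigma$ is antiholomorphic for $\JJ$, and $\sigma^*\mu=\bar\mu$.
\item[(iv)] $\|\mu\|_{C^r}+\|\JJ-\JJ_0\|_{C^r}\leq C_r\e$ for every $r$, with $C_r$ independent of $\Gamma$ and $\e$.
\item[(v)] $W$ is a pendulum zone for the Reeb flow of $\Gamma\cdot dx+\mu$, with hyperbolic orbit $\{z=\zeta,\ \vp=\pi\}$.
\end{itemize}
\end{prop}

\begin{proof}
Since $N$ is relatively compact, remark \ref{rem complex} (i) gives a constant $L$ with $|\im\vp|<L$ on $N\cap\{z\in D(10)\}$.

\underline{Step 1} (the inner form). On $\{(\vp,\psi,y):|\im\vp|<L+2,\ |y|<7.5\delta\}$ consider the holomorphic form
\[ \lam_P=\big(a(P)+b(P)y\big)\,d\vp+\big(Y(\zeta)+cP\big)\,d\psi,\qquad P=P(\vp,y). \]
Here $P=y^2+O(\e)$. If we identify $y$ with $w$, lemmas \ref{coordinate} (ii) and \ref{matching} (ii) give
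\begin{equation}\label{close}
\lam_P=\Gamma\cdot dx+O(\e).
\end{equation}

\underline{Step 2} (the transition map). Work on $\{|\im\vp|<L+2,\ 3\delta<|w|<7.25\delta\}$ and write $\tilde X=X+\chi T$. Let
\[ \Psi_1(\vp,\psi,w)=(\vp,\psi,y(\vp,w)),\qquad S(\vp,w)=b(w^2)\int_0^\vp\big(y(u,w)-A(w)\big)\,du. \]
The function $S$ is holomorphic, $2\pi$-periodic in $\vp$, and $S,\partial_wS=O(\e)$. Since $P\circ\Psi_1=w^2$, equation \eqref{match} yields
\[ \Psi_1^*\lam_P=\tilde X\,d\vp+Y\,d\psi+\partial_\vp S\,d\vp. \]
Define $\alpha(\vp,w)$ and $\beta(\vp,w)$ by the linear system
\[ \tilde X\alpha+Y\beta=S,\qquad(\partial_w\tilde X)\,\alpha+(\partial_wY)\,\beta=\partial_wS. \]
By lemmas \ref{coordinate} and \ref{matching} (i), its determinant is bounded away from zero, so $\alpha,\beta=O(\e)$. The two equations imply $\tilde X\,d\alpha+Y\,d\beta=\partial_\vp S\,d\vp$. Hence the map $\Psi_2(\vp,\psi,w)=(\vp+\alpha,\psi+\beta,w)$ satisfies
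\[ \Psi_2^*(\tilde X\,d\vp+Y\,d\psi)=\Psi_1^*\lam_P. \]
For small $\e$ the map $\Psi=\Psi_1\circ\Psi_2^{-1}$ is defined for $|\im\vp|<L+1$. It is holomorphic, commutes with conjugation, and
\begin{equation}\label{transition}
\Psi=\id+O(\e),\qquad\Psi^*\lam_P=\Gamma\cdot dx+\chi T\,k\cdot dx.
\end{equation}

\underline{Step 3} (interpolation). Fix a smooth function $\rho$ with $\rho=0$ on $[0,4\delta]$ and $\rho=1$ on $[5\delta,\infty)$. On $N_\Gamma$ put
\[ \Theta=\id+\rho(|w|)\,(\Psi-\id). \]
By Cauchy's estimates, $\Theta-\id$ is $O(\e)$ in each $C^r$-norm. Thus $\Theta$ is a local diffeomorphism into the domain of $\lam_P$, and it commutes with conjugation. On $N_\Gamma$ let $\JJ$ be the pullback under $\Theta$ of the standard complex structure, and let
\[ \mu=\Theta^*\lam_P-\Gamma\cdot dx. \]
For $|w|>5\delta$ the map $\Theta=\Psi$ is holomorphic and \eqref{transition} applies. So $\JJ$ and $\mu$ extend smoothly to $N$ by the formulas in (i), cf.\ remark \ref{rem complex} (ii). Claims (i), (ii) and (iii) hold by construction. Claim (iv) follows from \eqref{close}, lemma \ref{matching} (i) and Cauchy's estimates.

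\underline{Step 4} (the real dynamics). Restrict to real points. By (iv) and lemma \ref{coordinate} (i), $\Theta^*\lam_P$ is a contact form on $W$. With $E=a(P)+b(P)y$ we have $d\lam_P=E_y\,dy\wedge d\vp+c\,dP\wedge d\psi$. The kernel of this form is spanned by
\begin{equation}\label{field}
E_y\,\partial_\psi-2cy\,\partial_\vp+c\e\sin\vp\,\partial_y.
\end{equation}
Hence $P\circ\Theta$ is a first integral. Near $\partial W$ it equals $w^2$, so $W$ is invariant.

For $|w|\leq4\delta$ we have $\Theta=\id$. On the rest of $W$ we have $|y\circ\Theta|>3\delta$, so that $P\circ\Theta$ is regular and larger than $\e$ there. The critical set therefore consists of the two closed orbits $\{w=0,\ \vp=0\}$ and $\{w=0,\ \vp=\pi\}$, at the levels $-\e$ and $\e$. The components of the regular levels are closed orientable surfaces carrying a nowhere vanishing vector field, i.e.\ tori.

Along $\{y=0,\ \vp=\pi\}$ we have $E_y=b(\e)=\partial_wX(0)+O(\e)\neq0$. Using $\psi$ as time, the linearization of \eqref{field} in $(\vp,y)$ has the real eigenvalues $\pm c\sqrt{2\e}/b(\e)$, so this orbit is hyperbolic. The rest of the level $\{P=\e\}$ consists of the two cylinders $y=\pm\sqrt{\e(1+\cos\vp)}$, $|\vp|<\pi$. By \eqref{field} their orbits are homoclinic to it. This proves (v).
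\end{proof}

\section{Infinitely many resonances, proof of theorem III}\label{sec many}

The singular part added at one resonance changes the curve at all the others. We therefore choose the resonances one after another and solve all matching conditions simultaneously at every stage.

\begin{proof}[Proof of theorem III]
Choose $r\geq1$ and $\gamma_0>0$ with the following two properties. Every smooth form on $M$ within $C^r$-distance $2\gamma_0$ of $\lam_0$ is contact and lies in the given neighborhood. Every curve whose $2$-jet at a point of $K$ is within $2\gamma_0$ of that of $\Gamma_0$ is non-degenerate at this point. Put $C_*=2\sup_V|\chi|$.

\underline{Step 1} (notation). We shall choose $z_n\in I_n$, primitive $k_n\in\Z^2$ and $\delta_n>0$ such that the disks $D_n(s)=\{|z-z_n|<s\delta_n\}$ satisfy
\[ \overline{D_n(10)}\subset V\cap\{\re z\in I_n\}. \]
The disks $D_n(10)$ and $\iota D_n(10)$ are then pairwise disjoint. Let $\mathcal E_n$ be the Banach space of bounded real holomorphic functions on $(\C/2\pi\Z)-\overline{D_n(1)}$ with the norm $\|f\|_n=|k_n|\sup|f|$. For a sequence $T=(T_n)$ with $T_n\in\mathcal E_n$ and $\|T\|:=\sum_n\|T_n\|_n<\infty$ set
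\[ \Gamma[T]=\Gamma_0+\chi\sum_n\big(T_n\,k_n-(T_n\circ\iota)\,Qk_n\big),\qquad\Gamma^m[T]=\Gamma[T]-\chi T_m\,k_m. \]
Finite sequences are extended by zero. The curve $\Gamma^m[T]$ is holomorphic on $D_m(10)$, and there
\begin{equation}\label{lip}
\big|\Gamma^m[T]-\Gamma^m[\tilde T]\big|\leq C_*\|T-\tilde T\|.
\end{equation}

\underline{Step 2} (choosing the resonances). We construct finite sequences $T^n=(T^n_1,\ldots,T^n_n)$ and numbers $t_n>0$ by induction, starting with $T^0=0$ and $t_0=1$. Suppose the first $n-1$ stages are complete.

By condition (b) below and \eqref{fixed} at the earlier stages, the curve $\Gamma[T^{n-1}]$ is non-degenerate on $I_n$. Its tangent direction therefore varies strictly monotonically, and we find a resonant point $z_n\in I_n$ whose primitive vector has $|k_n|\geq n$. Apply section \ref{sec one} with $\Gamma_*=\Gamma[T^{n-1}]$ and $z_0=z_n$. This gives a small $\delta_n$, a number $\eta_n$, the ball $\BB_n=\BB(\eta_n)$ and, for small $\e$, a map $\TT_n:\BB_n\to\mathcal E_n$ on real curves. Choose $t_n$ with
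\[ t_n\leq t_{n-1}/2,\qquad4C_*t_n<\eta_n. \]
By lemma \ref{matching} and proposition \ref{gluing} we can fix $\e=\e_n$ so small that for all real $\Gamma\in\BB_n$:
\begin{itemize}
\item[(a)] $\|\TT_n(\Gamma)\|_n\leq t_n$, and $\TT_n$ has Lipschitz constant at most $2^{-n-1}/C_*$,
\item[(b)] the $C^2$-norm of $\chi\,\TT_n(\Gamma)\,k_n$ on $K-D_n(2)$ is at most $2^{-n}\gamma_0$,
\item[(c)] the objects in proposition \ref{gluing} satisfy $\|\mu\|_{C^{r+n}}+\|\JJ-\JJ_0\|_{C^{r+n}}\leq2^{-n}\gamma_0$.
\end{itemize}
We claim that there is $T^n\in\mathcal E_1\times\dots\times\mathcal E_n$ with
\begin{equation}\label{fixed}
\|T^n-T^{n-1}\|\leq2t_n,\qquad T^n_m=\TT_m\big(\Gamma^m[T^n]\big)\quad\text{for }m\leq n.
\end{equation}
Let $T$ lie in the closed ball of radius $2t_n$ around $T^{n-1}$ in this product. For $m\leq n$ we have
\[ \|T-T^{m-1}\|\leq2(t_m+\dots+t_n)\leq4t_m. \]
The center of $\BB_m$ is $\Gamma[T^{m-1}]=\Gamma^m[T^{m-1}]$, so \eqref{lip} shows $\Gamma^m[T]\in\BB_m$. Hence the map
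\[ \Phi(T)=\big(\TT_m(\Gamma^m[T])\big)_{m\leq n} \]
is defined on the ball. By (a) and \eqref{lip}, its Lipschitz constant is at most $\frac12$. By the induction hypothesis, $\Phi(T^{n-1})$ differs from $T^{n-1}$ only in the last entry, and by at most $t_n$. Thus $\Phi$ is a contraction of the ball into itself, and its fixed point satisfies \eqref{fixed}.

\underline{Step 3} (the limit). By \eqref{fixed}, the $T^n$ converge in norm to a sequence $T$ with $\|T-T^{m-1}\|\leq4t_m$ for all $m$. Therefore
\[ \Gamma^m[T]\in\BB_m,\qquad T_m=\TT_m\big(\Gamma^m[T]\big)\qquad\text{for all }m. \]
Apply proposition \ref{gluing} to each $\Gamma^m[T]$ and call the resulting objects $\mu_m,\JJ_m,N_m,W_m$. Define
\[ \lam=\lam_0+\sum_m(\mu_m-\iota^*\mu_m),\qquad\JJ=\JJ_0+\sum_m\big((\JJ_m-\JJ_0)+\iota^*(\JJ_m-\JJ_0)\big). \]
By (c), both series converge in $C^\infty$ on $N$. We have $\iota^*\lam=-\lam$ and $\sigma^*\lam=\bar\lam$. In particular $\lam$ restricts to a real form on $M$. By the choice of $\gamma_0$, this restriction is a contact form in the given neighborhood of $\lam_0$.

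\underline{Step 4} (analyticity). The terms of the series for $\JJ$ are supported in the pairwise disjoint open sets $N_m$ and $\iota N_m$. So each partial sum is an integrable complex structure. The equation $\JJ^2=-\id$ and the vanishing of the Nijenhuis tensor pass to $C^1$-limits. By theorem \ref{NN}, $(N,\JJ)$ is a complex manifold. On it $\iota$ is holomorphic and $\sigma$ is antiholomorphic.

We show that $\lam$ is $\JJ$-holomorphic. This means that at each point $\lam$ has type $(1,0)$ and $d\lam$ has type $(2,0)$. On $N_m$ we have $\JJ=\JJ_m$, and proposition \ref{gluing} (i), applied to all other terms, gives
\[ \lam=\Gamma^m[T]\cdot dx+\mu_m. \]
This form is holomorphic by proposition \ref{gluing} (ii). By symmetry, $\lam$ is holomorphic on $\iota N_m$. Now let $p\in N$ lie in none of these sets. Then $\JJ(p)=\JJ_0(p)$. Each single term of the series for $\lam$ is $\JJ_0$-holomorphic in some neighborhood of $p$. Since the series converges in $C^1$, the forms $\lam$ and $d\lam$ have the required types at $p$.

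The holomorphic atlas makes $N$ an analytic manifold. The fixed point set $M$ of the analytic involution $\sigma$ is an analytic submanifold, and the restrictions of $\lam$ and $\iota$ to it are analytic. A point of $M$ outside the closure of $\{z\in\bigcup_n(I_n\cup\iota I_n)\}$ has a neighborhood in $N$ on which $\JJ=\JJ_0$. This proves (i).

\underline{Step 5} (the dynamics). Claim (ii) is proposition \ref{gluing} (v). For (iii), let $p\in M$ lie outside all $W_m\cup\iota W_m$, and assume $z(p)\neq\pm1$ in the case of the sphere. Near $p$, each term of the series for $\lam$ has the form $f(z)\cdot dx$. So at $p$ we have $d\lam=dz\wedge(v\cdot dx)$ for some $v\in\R^2$, and $v\neq0$ because $\lam$ is contact. Hence $dz(R)=0$ at $p$, and the level set of $z$ through $p$ is invariant. For the sphere, the union of the two circles $\{z=\pm1\}$ is now the complement of an invariant set, so both circles are invariant.

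Finally, by remark \ref{rem complex} (ii), the $5$-jet of each $\mu_m$ vanishes along these circles. Together with the $C^\infty$-convergence this proves (iv).
\end{proof}

\section{Entropy and first integrals, proof of theorems I and II}\label{sec final}

We apply theorem III to the gaps of a Cantor set. Let $C\subset\overline I$ be a Cantor set, let $I_n$ be the components of $[\min C,\max C]-C$, and let $\lam$ be the resulting contact form.

\begin{lemma}\label{entropy}
The Reeb flow of $\lam$ has zero topological entropy.
\end{lemma}

\begin{proof}
Let $\nu$ be an ergodic invariant probability measure. Suppose that $\nu$ gives positive mass to one of the pendulum zones $W_n$, $\iota W_n$. Then it is carried by a component of a level set of the first integral there. By Poincar\'e recurrence it gives no mass to the homoclinic cylinders. If instead all zones have measure zero, then $z$ is $\nu$-almost everywhere constant by theorem III (iii).

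In both cases $\nu$ is carried by a closed orbit or by an invariant 2-torus. Continuous flows on closed surfaces have zero topological entropy \cite{young}, so $\nu$ has zero entropy. The claim follows from the variational principle, cf.\ \cite{walters}.
\end{proof}

\begin{lemma}\label{critical}
The closure of the union of the hyperbolic closed orbits contains $\{z\in C\cap I\}$ and its image under $\iota$. Every $C^1$ first integral $G$ has $dG=0$ on this closure.
\end{lemma}

\begin{proof}
Every neighborhood of a point $z\in C$ contains infinitely many gaps $I_n$. Thus a subsequence of the $\zeta_n$ converges to $z$. The circle $\{k_n\cdot x=\pi\bmod2\pi\}$ is $\pi/|k_n|$-dense in $\T$, and $|k_n|\geq n$. Together with $\iota^*\lam=-\lam$ this proves the first claim.

At a point of a closed orbit, $dG$ annihilates the flow direction and is fixed by the transpose of the linearized return map. If the orbit is hyperbolic, $1$ is not an eigenvalue of this map, so $dG=0$. The second claim follows by continuity.
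\end{proof}

\begin{proof}[Proof of theorem I]
Choose a Cantor set $C\subset I$ of Lebesgue measure $>(1-\gamma/2)|I|$. For $\Sigma=S^2$ choose $\tau$ small, so that $\lam_0$ is close to $\lam_\st$. Take $\lam$ close to $\lam_0$. The set $\{z\in C\cup\iota C\}$ has normalized contact volume $>1-\gamma/2$ for $\lam_\st$, and hence $>1-\gamma$ for $\lam$.

By theorem III (i) and proposition \ref{finsler}, the Reeb flow of $\lam$ is conjugate, by a volume-preserving diffeomorphism, to the geodesic flow of an analytic reversible Finsler metric in the given neighborhood. Claims (i)--(iii) now follow from lemmas \ref{entropy} and \ref{critical}. An analytic function on the connected manifold $S\Sigma$ is constant if it is critical on a set of positive measure.
\end{proof}

\begin{proof}[Proof of theorem II]
(i) Let $\Sigma=\T$, let $C\subset(\frac\pi4,\frac{3\pi}4)$ be a Cantor set of almost full measure in this interval, and take $\lam$ close to $\lam_\st$. By theorem III (i) and (iii), the tori $\{z=\frac\pi4\}$ and $\{z=\frac{3\pi}4\}$ are invariant and analytic for the new structure. Let $H$ be given by proposition \ref{finsler}, and write $(x,p)$ for the canonical coordinates on $T^*\T$. Since $H$ is close to the inclusion, the annulus
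\[ \mathbb A=H\big(\{\tfrac\pi4\leq z\leq\tfrac{3\pi}4\}\big)\cap\{x_2=0\} \]
is a global transverse section for the flow between the two tori. In the coordinates $(x_1,p_1)$ it has the form $\{g_-(x_1)\leq p_1\leq g_+(x_1)\}$ with analytic functions $g_-<g_+$.

The return map to $\mathbb A$ is analytic and preserves $dp_1\wedge dx_1$. It is $C^1$-close to
\[ (x_1,p_1)\mapsto\Big(x_1+\frac{2\pi p_1}{\sqrt{1-p_1^2}},\ p_1\Big), \]
so it is a monotone twist map. The return times are bounded above and below, so its entropy vanishes by lemma \ref{entropy}. By lemma \ref{critical} and transversality, the closure of its hyperbolic periodic points contains $\mathbb A\cap H(\{z\in C\})$. Every invariant $C^1$ function is critical on this set. Its relative area exceeds $1-\gamma$ if $C$ is large enough and $H$ is close enough to the inclusion.

Finally, with $g=g_+-g_-$, the analytic diffeomorphism
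\[ (x_1,p_1)\mapsto\Big(\frac{\int_0^{x_1}g}{\int_0^{2\pi}g},\ \frac{p_1-g_-(x_1)}{g(x_1)}\Big) \]
maps $\mathbb A$ onto $(\R/\Z)\times[0,1]$. It has constant Jacobian and preserves the verticals, so conjugating by it keeps all the stated properties.

(ii) Let $\Sigma=S^2$ and write $\Gamma_0=(\Gamma_{0,1},\Gamma_{0,2})$. Near the closed orbit $\{z=1\}$, the angle $x_1+x_2$ runs along the orbit, $x_1$ is a transverse polar angle, and
\[ \lam_0=\Gamma_{0,2}\,d(x_1+x_2)+(\Gamma_{0,1}-\Gamma_{0,2})\,dx_1. \]
Hence the return map of $\lam_0$ rotates the circle at level $z$ with rotation number $-\Gamma_{0,2}'/(\Gamma_{0,1}-\Gamma_{0,2})'$. At $z=1$ this number equals $2\tau/(1+\tau)$, and its derivative is non-zero because $\det(\Gamma_0',\Gamma_0'')\neq0$. The action $\Gamma_{0,1}-\Gamma_{0,2}$ also has non-zero derivative at $z=1$. Choose $\tau\in(0,1)$ with $2\tau/(1+\tau)=\omega$. Then the return map of $\lam_0$ has the multipliers $e^{\pm2\pi i\omega}$ and a non-zero first Birkhoff invariant.

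Now let $C\subset(0,1]$ be a Cantor set containing $1$, and let $\lam$ be as above. Take a local transverse section to the orbit $\{z=1\}$ which is analytic for the new structure, and analytic Darboux coordinates for $d\lam$ on it, centered at the orbit. The return map $f$ of $\lam$ is analytic and area-preserving. By theorem III (iv), it has the same $3$-jet at $0$ as the return map of $\lam_0$ to this section. So $f$ has the required multipliers and a non-zero first Birkhoff invariant.

For $s\in C-\{1\}$ close to $1$, the invariant solid torus $\{z\geq s\}$ meets the section in an $f$-invariant closed disk around $0$. On this disk $f$ has zero entropy by lemma \ref{entropy}. By lemma \ref{critical}, its boundary circle lies in the closure of the hyperbolic periodic points of $f$. These circles surround $0$ and shrink to $0$ as $s\to1$.

Let $G$ be the germ of an analytic first integral. Then $dG$ vanishes on all sufficiently small ones of these circles. On each line through $0$, the zeros of $dG$ therefore accumulate at $0$, and so $dG\equiv0$. An analytic conjugacy to the Birkhoff normal form would give a non-constant analytic first integral, namely the squared radius in the normalizing coordinates. Hence there is no such conjugacy.
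\end{proof}

\end{document}
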